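\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\ve}{\varepsilon}
\newcommand{\oT}{\overline T}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemm}[theor]{Lemma}
\newtheorem*{theora}{Theorem A}
\numberwithin{equation}{section}

\begin{document}

\title[Single layer potentials with square Dini coefficients]{Gradients of single layer
potentials and uniform rectifiability under a square Dini condition}
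\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a continuous uniformly elliptic matrix in $\R^{n+1}$, $n\ge1$, whose mean
oscillation satisfies $\int_0^1\omega_A(r)^2\,dr/r<\infty$, and let $\mu$ be an
$n$-AD-regular measure with compact support. We prove that the gradient of the single
layer potential of $-\Div A\nabla$, regularized by averaging over small balls, is bounded
in $L^2(\mu)$ if and only if $\mu$ is uniformly $n$-rectifiable. For every modulus of
continuity which is not square Dini, both implications fail. For the operator defined by
truncating the pointwise kernel, we prove the same equivalence when $A$ has Dini mean
oscillation, and we show that it fails for every modulus which is not Dini. The equivalence
was previously known for H\"older coefficients and, more generally, under a double Dini
condition.
\end{abstract}

\maketitle
\tableofcontents

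\section{Introduction}

This paper determines which moduli of continuity of the coefficients of an elliptic
operator ensure that the gradient of its single layer potential characterizes uniform
rectifiability.

A measure $\mu$ in $\R^{n+1}$ has \emph{$n$-growth} if $\mu(B(x,r))\le C_0r^n$ for all
balls. It is \emph{$n$-AD-regular} if moreover $\mu(B(x,r))\ge C_0^{-1}r^n$ for
$x\in\supp\mu$ and $0<r\le\diam\supp\mu$. It is \emph{uniformly $n$-rectifiable} if, in
addition, there are $c,M>0$ such that each of these balls contains a set of $\mu$-measure
at least $cr^n$ which is covered by an $M$-Lipschitz image of an $n$-dimensional ball of
radius $r$. David and Semmes \cite{DS1,DS2} asked whether an AD-regular measure whose Riesz
transform is bounded in $L^2(\mu)$ must be uniformly rectifiable. This was proved by
Mattila, Melnikov and Verdera \cite{MMV} in the plane, and by Nazarov, Tolsa and Volberg
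\cite{NTV} in codimension one in every dimension.

Let $A$ be a real $(n+1)\times(n+1)$ matrix function, not necessarily symmetric. We call it
\emph{elliptic} if $|A(x)|\le\Lambda$ and $A(x)\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ for some
$\Lambda$ and all $x,\xi$. Write $L_A=-\Div A\nabla$, let $\E_A$ be its fundamental
solution, and set $K(x,y)=\nabla_1\E_A(x,y)$. The single layer potential of a measure
$\nu$ is $S\nu(x)=\int\E_A(x,y)\,d\nu(y)$. One says that $T_\mu$ is bounded in $L^2(\mu)$
if the operators
\[
T_{\mu,\ve}f(x)=\int_{|x-y|>\ve}K(x,y)f(y)\,d\mu(y)
\]
are bounded uniformly in $\ve>0$.

Let $\mu$ be AD-regular with compact support. For H\"older continuous $A$, Prat, Puliatti
and Tolsa \cite[Theorem 1.1]{PPT} proved that $T_\mu$ is bounded in $L^2(\mu)$ if and only
if $\mu$ is uniformly rectifiable; the ``if'' part is due to Conde-Alonso, Mourgoglou and
Tolsa \cite{CMT}. To state the best subsequent result that we know of, put
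\[
\omega_{A,p}(r)=\sup_{x}\Bigl(\fint_{B(x,r)}\Bigl|A-\fint_{B(x,r)}A\Bigr|^p\Bigr)^{1/p},
\qquad \omega_A=\omega_{A,2}.
\]

\begin{theora}[Molero, Mourgoglou, Puliatti and Tolsa \cite{MMPT}]
Let $n\ge2$ and let $A$ be elliptic, with
\[
\int_0^1\omega_{A,1}(r)\log\frac1r\,\frac{dr}r<\infty
\quad\text{and}\quad \int_1^\infty\omega_{A,1}(r)\,\frac{dr}{r^{n}}<\infty .
\]
If $\mu$ is $n$-AD-regular with compact support, then $T_\mu$ is bounded in $L^2(\mu)$ if
and only if $\mu$ is uniformly $n$-rectifiable.
\end{theora}

The first hypothesis is the double Dini condition, which is also assumed in the later work
\cite{MMP}. We will go below the ordinary Dini condition. There, solutions need not have
bounded gradients \cite{JMV}, and $K(x,y)$ may be undefined on $\supp\mu$. So we replace
truncation by averaging and consider
\[
\oT_{\mu,\ve}f(x)=\fint_{B(x,\ve)}\nabla S(f\mu)(z)\,dz .
\]
This makes sense for every elliptic matrix (Lemma \ref{energy}). We say that $\oT_\mu$ is
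bounded in $L^2(\mu)$ if these operators are bounded uniformly in $\ve>0$. The main result
of the paper is the next one.

\begin{theor}\label{teo1}
Let $n\ge1$ and let $A$ be a continuous elliptic matrix such that
\begin{equation}\label{sqdini}
\int_0^1\omega_A(r)^2\,\frac{dr}r<\infty .
\end{equation}
For an $n$-AD-regular measure $\mu$ in $\R^{n+1}$ with compact support, the following are
equivalent:
\begin{enumerate}
\item[(a)] $\mu$ is uniformly $n$-rectifiable;
\item[(b)] $\oT_\mu$ is bounded in $L^2(\mu)$;
\item[(c)] the maximal operator
$f\mapsto\sup_{\ve>0}\fint_{B(\cdot,\ve)}|\nabla S(f\mu)|$ is bounded in $L^2(\mu)$.
\end{enumerate}
\end{theor}

When $A$ has Dini mean oscillation, we will see that the boundedness of $\oT_\mu$ is
equivalent to that of $T_\mu$. Thus Theorem \ref{teo1} contains Theorem A and the following
strengthening of it.

\begin{theor}\label{teo2}
Let $n\ge1$ and let $A$ be elliptic, with $\int_0^1\omega_{A,1}(r)\,dr/r<\infty$. If $\mu$
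is $n$-AD-regular with compact support, then $T_\mu$ is bounded in $L^2(\mu)$ if and only
if $\mu$ is uniformly $n$-rectifiable.
\end{theor}

Both theorems are optimal. By a \emph{modulus} we mean a continuous, increasing, concave
function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We write $A\in C^\omega$ if
$|A(x)-A(y)|\le\omega(|x-y|)$ for all $x,y$. We call $\mu$ \emph{purely unrectifiable} if
it vanishes on every Lipschitz image of $\R^n$.

\begin{theor}\label{teo3}
Let $n\ge1$ and let $\omega$ be a modulus. In each of the following cases there are a
symmetric elliptic matrix $A\in C^\omega$ and a compactly supported $n$-AD-regular measure
$\mu$ in $\R^{n+1}$ with the stated properties.
\begin{enumerate}
\item[(a)] If $\int_0^1\omega(r)^2\,dr/r=\infty$: $\mu$ is uniformly $n$-rectifiable and
$\oT_\mu$ is not bounded in $L^2(\mu)$.
\item[(b)] If $\int_0^1\omega(r)^2\,dr/r=\infty$: $\mu$ is purely unrectifiable and
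$\oT_\mu$ is bounded in $L^2(\mu)$.
\item[(c)] If $\int_0^1\omega(r)\,dr/r=\infty$: $\mu$ is purely unrectifiable, $K(x,y)$
exists as a classical gradient for all distinct $x,y\in\supp\mu$, and $T_\mu$ is bounded in
$L^2(\mu)$.
\end{enumerate}
\end{theor}

So the theorem of \cite{PPT} holds for all $A\in C^\omega$ exactly when $\omega$ is Dini if
one uses $T_\mu$, and exactly when $\omega$ is square Dini if one uses $\oT_\mu$. For
moduli behaving like $(\log\frac1r)^{-\gamma}$, Theorem A needs $\gamma>2$, Theorem
\ref{teo2} needs $\gamma>1$, and Theorem \ref{teo1} needs $\gamma>1/2$. Our results concern
AD-regular measures only. In \cite{MMPT}, Theorem A is derived from a comparison of
operator norms which holds for all compactly supported measures with $n$-growth, and we do
not extend that comparison.

The proofs in \cite{CMT,PPT,MMPT} compare $K$ pointwise with a constant coefficient kernel
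and sum the errors over all scales. Under \eqref{sqdini} these errors are not summable. We
work instead in a space of vector fields on $\R^{n+1}$ which is preserved by the projection
onto gradients, and on which multiplication by $A-I$ has small norm. This gives a
comparison with the Laplacian near any uniformly rectifiable set. To treat a measure which
is not known to be uniformly rectifiable, we stop at the first scale where its truncated
Riesz transform becomes large. Above that scale the measure is uniformly rectifiable by
\cite{NTV}, and the comparison applies.

Several ideas come from earlier work. Perturbation in $L^2$ with weight $\dist^{-1}$ under
a small Carleson condition was developed in the half-space by Auscher and Axelsson
\cite{AA}; see also \cite{HMM} for layer potentials there. Lemma \ref{lemY} has a planar
precursor in the work of Astala and Gonz\'alez \cite{AG}. Lemma \ref{lemZ} is a version of
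the integration by parts behind Dahlberg's bilinear estimate \cite{Dah}. Part (a) of Theorem
\ref{teo3} adapts the classical examples of singular elliptic measure \cite{CFK,FJK}, and
the quasiconformal extension that we use is similar to the one of Semmes \cite{Se}. David
and Mayboroda \cite{DM} showed that suitable discontinuous coefficients can make a Cantor
set behave like a line for elliptic measure. Parts (b) and (c) are in that spirit, although
the constructions are different.

\section{Preliminaries}

\subsection{General notation}
We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The
centered maximal operator of a measure $\mu$ is $M_\mu$. The fundamental solution of
$-\Delta$ is $\Theta$. We denote by $\RR_{\mu,\ve}$ the truncated Riesz transform, normalized
to have kernel $\nabla\Theta(x-y)\chi_{|x-y|>\ve}$, and we set
$\RR_{\mu,*}f=\sup_\ve|\RR_{\mu,\ve}f|$.

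\subsection{$\beta$-numbers and singular integrals}
Let $\sigma$ be $n$-AD-regular with support $F$, and put
\[
\beta(\xi,t)=\inf_L\frac1{t^{n+1}}\int_{B(\xi,t)}\dist(y,L)\,d\sigma(y),
\]
where $L$ runs over all hyperplanes. If $\sigma$ is uniformly $n$-rectifiable, then
\begin{align}
\int_{B(\xi,r)}\int_0^r\beta(\zeta,t)^2\,\frac{dt}t\,d\sigma(\zeta)&\le Cr^n
\qquad(\xi\in F,\ r>0),\label{geom}\\
\|\RR_{\sigma,*}g\|_{L^2(\sigma)}&\le C\|g\|_{L^2(\sigma)},\label{maxriesz}\\
\int_{\R^{n+1}\setminus F}|\nabla^2\Theta*(g\sigma)|^2\dist(x,F)\,dx
&\le C\|g\|_{L^2(\sigma)}^2.\label{usfe}
\end{align}
Here $C$ depends only on $n$ and on the AD-regularity and uniform rectifiability constants.
See \cite{DS1,DS2}, and also \cite[Theorem 1.3]{HMMM} for \eqref{usfe}. Conversely, by
\cite{NTV}, if $\|\RR_{\sigma,\ve}\|_{L^2(\sigma)\to L^2(\sigma)}\le N$ for all $\ve>0$,
then $\sigma$ is uniformly $n$-rectifiable, with constants depending only on $n$, $C_0$ and
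$N$. See \cite[Theorem 1.2]{DT} for an explicit bound.

\subsection{Localization}\label{secloc}
Let $\mu$ be $n$-AD-regular with compact support $E$. Given $x\in E$ and a small $r>0$,
take a generation of David cubes \cite[Appendix 1]{Dav} whose diameters are comparable to
$r$ and at most $r/2$. Let $\mu_{x,r}$ be the restriction of $\mu$ to the union of those
which meet $B(x,r/2)$. Then
\[
\mu|_{B(x,r/2)}\le\mu_{x,r}\le\mu|_{B(x,r)}.
\]
Every ball of radius $s\le r$ centered on $\supp\mu_{x,r}$ contains a ball centered on $E$,
of radius comparable to $s$, on which $\mu_{x,r}=\mu$. Hence $\mu_{x,r}$ is AD-regular, and
it is uniformly rectifiable if $\mu$ is, with constants independent of $x$ and $r$.

Call $x\in E$ \emph{good} if the Lipschitz image condition holds, with uniform constants,
for all small balls centered on $E$ near $x$. This notion is invariant under affine maps. If
some $\mu_{x,r}$ is uniformly rectifiable, then $x$ is good. If all points of $E$ are good,
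then $\mu$ is uniformly rectifiable, by compactness.

\subsection{Partial differential equations}
The fundamental solution is constructed in \cite{HK} for $n\ge2$. For $n=1$ see \cite{KR};
in this case it is determined up to additive constants, which play no role here. Its size
estimates, Caccioppoli's inequality and scaling give
\begin{equation}\label{annulus}
\int_{r<|x-y|\le2r}|K(x,y)|^2\,dx\lesssim r^{1-n},
\end{equation}
with a constant depending only on $n$ and $\Lambda$.

\begin{lemm}\label{energy}
Let $A$ be elliptic, let $\mu$ have $n$-growth, and let $f\in L^2(\mu)$ be supported in a
ball $B$ of radius $\ell$. Then
\[
\|\nabla S(f\mu)\|_{L^2(2B)}\lesssim\ell^{1/2}\|f\|_{L^2(\mu)}.
\]
If $n\ge2$, one may replace $2B$ by $\R^{n+1}$.
\end{lemm}

\begin{proof}
By Cauchy--Schwarz in $y$ and \eqref{annulus}, the part $r<|x-y|\le2r$ of the kernel
contributes a function whose squared $L^2$ norm is at most
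$C\min(r,\ell)^nr^{1-n}\|f\|^2_{L^2(\mu)}$. Sum the square roots over dyadic $r\le3\ell$, or
over all dyadic $r$ when $n\ge2$.
\end{proof}

In particular $S(f\mu)\in W^{1,2}_{loc}$, and $L_AS(f\mu)=f\mu$ in the weak sense.

\section{The comparison with the Laplacian and the approximating measure}\label{sec3}

Fix $C_0>1$. A triple $(\sigma,\mu,\ve)$, with $0<\ve\le1$, is \emph{admissible} if:
\begin{itemize}
\item $\sigma$ is uniformly $n$-rectifiable, $F=\supp\sigma\subset\overline B(0,1)$, and
$C_0^{-1}r^n\le\sigma(B(\xi,r))\le C_0r^n$ for $\xi\in F$ and $0<r\le1$;
\item $\mu$ has $n$-growth with constant $C_0$, and $\dist(x,F)\le\ve$ for all
$x\in\supp\mu$.
\end{itemize}
We denote by $C_\sigma$ constants which depend only on $n$, $C_0$ and the uniform
rectifiability constants of $\sigma$. Set
\[
\Omega=B(0,6),\qquad G_f=\nabla\Theta*(f\mu),\qquad
\MM_\ve G(x)=\sup_{r\ge\ve}\fint_{B(x,r)}|G|\chi_\Omega .
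\]
Theorem \ref{teo1} rests on the following estimate.

\begin{prop}\label{main}
Let $(\sigma,\mu,\ve)$ be admissible. There is $\eta>0$, depending only on $n$, $C_0$ and
the uniform rectifiability constants of $\sigma$, with the following property. Suppose that
\begin{equation}\label{small}
\sup_{B(0,10)}|A-I|\le\eta\quad\text{and}\quad
\int_0^{200}\omega_A(t)^2\,\frac{dt}t\le\eta^2 .
\end{equation}
Let $f\in L^2(\mu)$, let $u\in W^{1,2}(\Omega)$ solve $L_Au=f\mu$ in $\Omega$, and put
$\mathcal I=\|f\|_{L^2(\mu)}+\|\nabla u\|_{L^2(\Omega)}$. Then
\begin{align}
\|\MM_\ve(\nabla u-G_f)\|_{L^2(\mu)}&\le C(n,C_0)\,\mathcal I,\label{comp1}\\
\|\MM_\ve(\nabla u)\|_{L^2(\mu)}&\le C_\sigma\,\mathcal I.\label{comp2}
\end{align}
\end{prop}

It is essential that the constant in \eqref{comp1} does not depend on the uniform
rectifiability constants. We will apply this estimate with the following measure $\sigma$.

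\begin{lemm}\label{approx}
Let $\mu$ be supported in $\overline B(0,1/2)$, with $\mu(B(x,r))\approx r^n$ for
$x\in\supp\mu$ and $0<r\le1$. Let $\ve\le1/2$, and assume that
$\|\RR_{\mu,t}\|_{L^2(\mu)\to L^2(\mu)}\le N$ for all $t\ge\ve$. Then there is $\sigma$ such
that $(\sigma,\mu,\ve)$ is admissible, where $C_0$ depends only on $n$ and the regularity
constant of $\mu$. The uniform rectifiability constants of $\sigma$ depend only on these
and on $N$.
\end{lemm}

\begin{proof}
Take a maximal $\ve$-separated set $\{x_i\}\subset\supp\mu$ and a Borel partition $\{P_i\}$
of $\supp\mu$ with $B(x_i,\ve/2)\cap\supp\mu\subset P_i\subset\overline B(x_i,\ve)$. Let
$\sigma_i$ be the uniform measure of mass $\mu(P_i)\approx\ve^n$ on an $n$-dimensional disc
$D_i$ with center $x_i$ and radius $\ve/4$. Then $\sigma=\sum_i\sigma_i$ has the required
regularity.

Given $g\in L^2(\sigma)$, let $f=\fint g\,d\sigma_i$ on $P_i$. For $t>0$,
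$t'=\max(t,\ve)$, $\xi\in D_i$ and $x\in P_i$, we have
\[
|\RR_{\sigma,t}g(\xi)-\RR_{\sigma_i,t}g(\xi)-\RR_{\mu,t'}f(x)|\lesssim M_\sigma g(\xi).
\]
Indeed, the indices $j$ with $|x_j-x_i|\le10t'$ are handled by the size of the kernel,
since distinct discs are at distance at least $\ve/2$. For the other indices, $g\sigma_j$
and $f\mu|_{P_j}$ have the same mass, and the kernels differ by at most
$C\ve|x_i-x_j|^{-n-1}$. Square the inequality, integrate against
$d\sigma_i(\xi)\,d\mu(x)/\mu(P_i)$, and sum over $i$. As the Riesz transform is bounded on a
hyperplane, we get $\|\RR_{\sigma,t}\|\lesssim1+N$ for all $t>0$. Now apply \cite{NTV}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teo1} using Proposition \ref{main}]
Clearly (c) implies (b). Fix $x_0\in E=\supp\mu$. Subtracting a constant antisymmetric
matrix from $A$ does not change $L_A$. So, after a linear change of variable, we may assume
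that $A(x_0)=I$. This preserves the hypotheses and conditions (a) and (c). In (b), it
replaces $B(x,\ve)$ by $x+\ve\mathcal B$ for a fixed ellipsoid $\mathcal B$.

For small $r$, let $\mu_r$ be $(2r)^{-n}$ times the image of $\mu_{x_0,r}$ under
$x\mapsto(x-x_0)/(2r)$, and let $A_r(x)=A(x_0+2rx)$. The measures $\mu_r$ are supported in
$\overline B(0,1/2)$ and are uniformly AD-regular at scales up to $1$. By continuity and
\eqref{sqdini}, for each $\eta>0$ the matrix $A_r$ satisfies \eqref{small} when $r$ is small
enough.

\medskip\noindent\emph{(a) implies (c).}
The triples $(\mu_r,\mu_r,\ve)$ are admissible, with constants independent of $r$ and
$\ve$. Fix $r$ so small that Proposition \ref{main} applies at the scales $r$ and
$r'=r/24$. Split $f=f_1+f_2$, with $f_1=f\chi_{B(x_0,r/2)}$. Apply \eqref{comp2} to
$S(f_1\mu)$ at scale $r$. Apply it also to $S(f_2\mu)$ at scale $r'$, with zero right-hand
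side; this is possible because at that scale $\Omega$ corresponds to $B(x_0,r/2)$. Letting
$\ve\to0$ and using Lemma \ref{energy}, we obtain
\[
\int_{B(x_0,r'/2)}\sup_{s\le r'}\Bigl(\fint_{B(x,s)}|\nabla S(f\mu)|\Bigr)^2d\mu(x)
\le C\|f\|^2_{L^2(\mu)},
\]
with $C$ independent of $f$. Finitely many such neighborhoods cover $E$. The averages over
balls whose radius is bounded below are controlled by Lemma \ref{energy}. This proves (c).

\medskip\noindent\emph{(b) implies (a).}
Suppose that (b) holds and (a) fails. Choose $x_0$ to be a point which is not good in the
sense of Subsection \ref{secloc}. Then no $\mu_r$ is uniformly rectifiable. By \cite{NTV},
the function $m_r(t)=\|\RR_{\mu_r,t}\|_{L^2(\mu_r)\to L^2(\mu_r)}$ is unbounded. Also
$m_r(t)=0$ for $t\ge1$, and $|m_r(t)-m_r(t')|\le C$ when $t/2\le t'\le t$. Here and below,
$C$ does not depend on $r$.

Let $N$ be large, and let $\ve$ be the largest number of the form $2^{-k}$ with
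$m_r(\ve)>N$. Then $m_r(t)\le N+C$ for all $t\ge\ve$, and $\ve\le2^{-N/C}$. Lemma
\ref{approx} gives an admissible triple $(\sigma,\mu_r,\ve)$ whose constants depend on $N$
but not on $r$. Thus we may fix $r$, depending on $N$, so small that Proposition \ref{main}
applies to $A_r$.

Let $f\in L^2(\mu_r)$, and let $u$ be the single layer potential of $f\mu_r$ for $L_{A_r}$.
By Lemma \ref{energy}, $\mathcal I\le C\|f\|_{L^2(\mu_r)}$. For $x\in\supp\mu_r$ we have
$x+\ve\mathcal B\subset\Omega$, since $N$ is large. By the size and smoothness of
$\nabla\Theta$, the average of $G_f$ on $x+\ve\mathcal B$ differs from
$\RR_{\mu_r,\ve}f(x)$ by at most $CM_{\mu_r}f(x)$. Therefore
\[
|\RR_{\mu_r,\ve}f(x)|\le\Bigl|\fint_{x+\ve\mathcal B}\nabla u\Bigr|
+C\MM_\ve(\nabla u-G_f)(x)+CM_{\mu_r}f(x).
\]
The first term is controlled in $L^2(\mu_r)$ by (b), which is invariant under rescaling and
restriction of the measure. The second one is controlled by \eqref{comp1}. So
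$N<m_r(\ve)\le C$ with $C$ independent of $N$, a contradiction.
\end{proof}

\subsection{Scheme of the proof of Proposition \ref{main}}
Let $\Pi=\nabla\Delta^{-1}\Div$ be the orthogonal projection of $L^2(\R^{n+1};\R^{n+1})$
onto gradients. Up to a harmonic vector field and a cutoff, $\nabla u$ equals
$G_f-\Pi((A-I)\nabla u)$. In Section \ref{sec4} we introduce a space $X=Y+Z$ which controls
$\MM_\ve$, and we estimate $G_f$ in it. In Section \ref{sec5} we prove that $\Pi$ maps $Y$
and $Z$ into $X$. In Section \ref{sec6} we check that multiplication by $A-I$ is small, and
we absorb the last term.

\section{The spaces $X$, $Y$ and $Z$}\label{sec4}

In Sections \ref{sec4}--\ref{sec6} an admissible triple is fixed. The constants implicit in
$\lesssim$ depend only on $n$ and $C_0$.

\subsection{Definitions}
Let $\rho(x)=\ve+\dist(x,F)$. This function is $1$-Lipschitz, and $\ve\le\rho\le8$ in
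$\Omega$. For $\xi\in F$ put
\[
\Gamma(\xi)=\{x\in\Omega:|x-\xi|<2\rho(x)\},\qquad \NN G(\xi)=\sup_{\Gamma(\xi)}|G|.
\]
For scalar, vector or matrix functions on $\Omega$, define
\[
\|R\|_Y^2=\int_\Omega|R|^2\,\frac{dx}\rho,\qquad
\|G\|_Z=\|\rho\nabla G\|_Y+\|\NN G\|_{L^2(\sigma)},
\]
where the elements of $Z$ are locally Lipschitz. Let
\[
\|G\|_X=\inf\{\|G_1\|_Y+\|G_2\|_Z:G=G_1+G_2\}.
\]
Since $\rho\ge\ve$, every function in $L^2(\Omega)$ has finite norm in $Y$, and so in $X$.
We also use the Carleson norm
\[
\|a\|_\CC^2=\sup_{\xi\in F,\,r\ge\ve}\frac1{r^n}\int_{\Omega\cap B(\xi,r)}|a|^2\,\frac{dx}\rho .
\]

By AD-regularity, $|\{x\in\Omega\cap B(\xi,r):\rho(x)\le t\}|\lesssim r^nt$. It follows that
\begin{equation}\label{easycar}
\|\rho\|_\CC+\|\ve/\rho\|_\CC\lesssim1 .
\end{equation}
Carleson's embedding takes the form
\begin{equation}\label{carleson}
\|aG\|_Y\lesssim\|a\|_\CC\,\|\NN G\|_{L^2(\sigma)} .
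\end{equation}
Indeed, if $|G(x)|>\lambda$ and $\hat x\in F$ is a point nearest to $x$, then
$x\in B(\hat x,\rho(x))$ and $\NN G>\lambda$ on $F\cap B(\hat x,\rho(x))$. Apply Vitali's
covering lemma to these balls and integrate in $\lambda$.

We have $\sigma(B(x,2\rho(x)))\approx\rho(x)^n$ for $x\in\Omega$. So, by Fubini, for
$g\ge0$, $\xi\in F$ and $r\ge\ve$,
\begin{equation}\label{fubini}
\int_{\Omega\cap B(\xi,r)}g\,dy\lesssim
\int_{B(\xi,5r)}\int_{\Gamma(\zeta)\cap B(\xi,r)}\frac{g(y)}{\rho(y)^n}\,dy\,d\sigma(\zeta).
\end{equation}
Summation over dyadic annuli gives
\begin{equation}\label{tail}
\int\frac{d\sigma(\zeta)}{(\ve+|y-\zeta|)^{n+s}}\lesssim_s\rho(y)^{-s}\qquad(s>0).
\end{equation}
For $R\in Y$, define
\[
R^*(\xi)^2=\int_\Omega\frac{|R(y)|^2\,dy}{(\ve+|\xi-y|)^{n+1/2}\rho(y)^{1/2}}.
\]
By \eqref{tail}, $\|R^*\|_{L^2(\sigma)}\lesssim\|R\|_Y$. For $r\ge\ve$ we have $\rho\le2r$
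in $B(\xi,r)$, and Cauchy--Schwarz yields
\begin{equation}\label{Rstar}
\frac1{r^{n+1}}\int_{\Omega\cap B(\xi,r)}|R|\,dy\lesssim
\frac1{r^{n+3/4}}\int_{\Omega\cap B(\xi,r)}\frac{|R|}{\rho^{1/4}}\,dy\lesssim R^*(\xi).
\end{equation}

\begin{lemm}\label{lemmax}
We have $\|\MM_\ve G\|_{L^2(\mu)}\lesssim\|G\|_X$.
\end{lemm}

\begin{proof}
Let $G=G_1+G_2$. On $F$, $\MM_\ve G_1\lesssim G_1^*$ by \eqref{Rstar}. Since
$\int_{\Gamma(\zeta)\cap B(\zeta,6r)}\rho^{-n}dy\lesssim r$, \eqref{fubini} gives
$\MM_\ve G_2\lesssim M_\sigma(\NN G_2)$ on $F$. This proves the estimate in $L^2(\sigma)$.
For $x\in\supp\mu$ we have
$\MM_\ve G(x)^2\lesssim\ve^{-n}\int_{B(x,2\ve)}(\MM_\ve G)^2d\sigma$. Integrate in $\mu$ and
use its growth.
\end{proof}

\subsection{Whitney balls}
Cover $\Omega$ by finitely many balls $W_i=B(x_i,\rho_i/10)$, with $x_i\in\Omega$ and
$\rho_i=\rho(x_i)$, such that the balls $\frac15W_i$ are disjoint. Then $\rho\approx\rho_i$
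in $5W_i$, and the balls $5W_i$ have bounded overlap. Let $\xi_i\in F$ be a point nearest to
$x_i$.

Suppose that numbers $\gamma_i\ge0$ satisfy $\gamma_i\lesssim\gamma(\zeta,t)$ whenever
$\zeta\in F\cap B(\xi_i,\rho_i)$ and $11\rho_i<t<22\rho_i$. Each pair $(\zeta,t)$ occurs for
a bounded number of indices $i$. Also, $\rho_i\lesssim r$ if $2W_i$ meets $B(\xi,r)$, with
$\xi\in F$ and $r\ge\ve$. Hence
\begin{equation}\label{packing}
\Bigl\|\sum_i\gamma_i\chi_{2W_i}\Bigr\|_\CC^2\lesssim\sup_{\xi\in F,\,r>0}\frac1{r^n}
\int_{B(\xi,r)}\int_0^{\min(r,200)}\gamma(\zeta,t)^2\,\frac{dt}t\,d\sigma(\zeta).
\end{equation}

\subsection{The harmonic single layer potential}
Fix a smooth radial function $\phi\ge0$ with integral $1$, supported in $B(0,1)$. Put
$\phi_t=t^{-n-1}\phi(\cdot/t)$ and
\[
G^\flat(x)=(\phi_{\rho(x)/4}*G)(x),\qquad\Theta_t=\Theta*\phi_t .
\]
By the mean value property, $\Theta_t(z)=\Theta(z)$ for $|z|\ge t$. By homogeneity, the
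derivatives of order $j\ge0$ of $\nabla\Theta_t(z)$ in $(z,t)$ are $O((t+|z|)^{-n-j})$. For
$g\in L^2(\sigma)$ and $y\in\Omega$, set
\[
\PP g(y)=\int\frac{\rho(y)\,|g(\zeta)|}{(\rho(y)+|y-\zeta|)^{n+1}}\,d\sigma(\zeta),\qquad
Qg(y)=\rho(y)\int\nabla^2\Theta_{\rho(y)/4}(y-\zeta)\,g(\zeta)\,d\sigma(\zeta).
\]
Then $|Qg|\lesssim\PP g$ and $\NN(\PP g)\lesssim M_\sigma g$. So \eqref{easycar} and
\eqref{carleson} give
\begin{equation}\label{poisson}
\|(\ve/\rho)\PP g\|_Y\lesssim\|g\|_{L^2(\sigma)} .
\end{equation}
We claim that
\begin{equation}\label{Qbound}
\|Qg\|_Y\le C_\sigma\|g\|_{L^2(\sigma)},\qquad\|Q1\|_\CC\le C_\sigma .
\end{equation}
Where $\dist(y,F)\ge\ve$, we have $Qg=\rho\,\nabla^2\Theta*(g\sigma)$ and
$\rho\le2\dist(y,F)$, so \eqref{usfe} applies. Elsewhere $\rho\le2\ve$ and \eqref{poisson}
applies. For the second estimate, use the first one with $g=\chi_{B(\xi,2r)}$ and note that
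$|Q(1-g)|\lesssim\rho/r$ in $B(\xi,r)$.

\begin{lemm}\label{lemGf}
We have $\|G_f\|_X\le C_\sigma\|f\|_{L^2(\mu)}$.
\end{lemm}

\begin{proof}
Let $y\in\supp\mu$. The kernels of $G_f$ and $G_f^\flat$ differ only when
$|x-y|<\rho(x)/4$. Since $\rho(y)\le2\ve$, this forces $|x-y|<\ve$. By Cauchy--Schwarz and
the growth of $\mu$,
\[
|G_f-G_f^\flat|^2(x)\lesssim\Bigl(\int_{B(x,\ve)}\frac{|f|\,d\mu}{|x-y|^n}\Bigr)^2
\lesssim\ve^{1/2}\int_{B(x,\ve)}\frac{|f|^2\,d\mu}{|x-y|^{n+1/2}} .
\]
Integrating in $x$ and using $\rho\ge\ve$, we get
$\|G_f-G_f^\flat\|_Y\lesssim\|f\|_{L^2(\mu)}$.

Next we move $f\mu$ onto $F$. Put
\[
g(\zeta)=\int\frac{\chi_{B(y,2\ve)}(\zeta)}{\sigma(B(y,2\ve))}\,f(y)\,d\mu(y),
\]
and define $\tilde g$ in the same way with $|f|$ in place of $f$. By Schur's test,
$\|\tilde g\|_{L^2(\sigma)}\lesssim\|f\|_{L^2(\mu)}$. Let
$G=(\nabla\Theta*(g\sigma))^\flat$ and $D=G_f^\flat-G$. Mass has been moved by at most
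$2\ve$, so the bounds for $\Theta_t$ give
\[
|D|+\rho|\nabla D|\lesssim(\ve/\rho)\PP\tilde g .
\]
Hence $\|D\|_Z\lesssim\|f\|_{L^2(\mu)}$. The same bounds give
\[
\NN G\lesssim\RR_{\sigma,*}g+M_\sigma g,\qquad\rho|\nabla G|\lesssim|Qg|+(\ve/\rho)\PP g .
\]
The last term comes from differentiating $\rho$ in $\Theta_{\rho(x)/4}$. It occurs only
where $\dist(x,F)\le\rho(x)/4$, and there $\rho\approx\ve$. We conclude by
\eqref{maxriesz}, \eqref{poisson} and \eqref{Qbound}.
\end{proof}

\section{The projection onto gradients}\label{sec5}

Functions on $\Omega$ are extended by zero before applying $\Pi$. Recall that
$\Pi R=-\nabla^2\Theta*R$ in the sense of distributions.

\subsection{The estimate on $Y$}

\begin{lemm}\label{lemY}
For every vector field $R\in Y$, we have $\|\Pi R\|_X\le C_\sigma\|R\|_Y$.
\end{lemm}

\begin{proof}
Let
\[
G(x)=(\Pi R)^\flat(x)=-\int\nabla^2\Theta_{\rho(x)/4}(x-y)R(y)\,dy .
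\]
We will show that $\Pi R-G\in Y$ and $G\in Z$.

\medskip\noindent{\bf Estimate of $\Pi R-G$.}
Put $R_i=R\chi_{5W_i}$. The field $\Pi(R-R_i)$ is harmonic in $5W_i$, and
$B(x,\rho(x)/4)\subset5W_i$ for $x\in W_i$. Thus $\Pi R-G=\Pi R_i-(\Pi R_i)^\flat$ in $W_i$,
and so $\|\Pi R-G\|_{L^2(W_i)}\lesssim\|R_i\|_{L^2}$. Square, divide by $\rho_i$ and sum. We
get $\|\Pi R-G\|_Y\lesssim\|R\|_Y$.

\medskip\noindent{\bf Estimate of $\rho\nabla G$.}
By the bounds for $\Theta_t$ and Cauchy--Schwarz,
\[
\rho(x)|\nabla G(x)|^2\lesssim\rho(x)\Bigl(\int\frac{|R(y)|\,dy}{(\rho(x)+|x-y|)^{n+2}}\Bigr)^2
\lesssim\int\frac{|R(y)|^2\,dy}{(\rho(x)+|x-y|)^{n+2}} .
\]
Since $\rho(x)+|x-y|\approx\rho(y)+|x-y|$, integration in $x$ gives
$\|\rho\nabla G\|_Y\lesssim\|R\|_Y$.

\medskip\noindent{\bf Estimate of $\NN G$.}
For $\zeta\in F$, let $h(\zeta)=\int\nabla^2\Theta_{\rho(y)/4}(y-\zeta)R(y)\,dy$. Then
$\int hg\,d\sigma=\int_\Omega(Qg)R\,dy/\rho$. By \eqref{Qbound} and duality,
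$\|h\|_{L^2(\sigma)}\le C_\sigma\|R\|_Y$.

Fix $\xi\in F$ and $x\in\Gamma(\xi)$, and put $r=\rho(x)$. Take $\psi\ge0$ supported in
$B(\xi,r)$, with $\int\psi\,d\sigma=1$ and $|\psi|+r|\nabla\psi|\lesssim r^{-n}$. Then
\[
G(x)+\int h\psi\,d\sigma=\int J(y)R(y)\,dy,\qquad
J(y)=\frac{Q\psi(y)}{\rho(y)}-\nabla^2\Theta_{r/4}(x-y).
\]
If $|y-\xi|\ge10r$, then both regularized kernels in $J$ coincide with $\nabla^2\Theta$. So
$|J(y)|\lesssim r|y-\xi|^{-n-2}$. By \eqref{Rstar}, applied on dyadic annuli, these $y$
contribute at most $CR^*(\xi)$.

If $|y-\xi|<10r$, write $\psi(\zeta)=\psi(y)+(\psi(\zeta)-\psi(y))$ in the definition of
$Q\psi(y)$. Using $|\psi(\zeta)-\psi(y)|\lesssim r^{-n-3/4}|\zeta-y|^{3/4}$, \eqref{tail},
and $\rho(y)\le11r$, we get
\[
|J(y)|\lesssim\frac{|Q1(y)|}{r^n\rho(y)}+\frac1{r^{n+3/4}\rho(y)^{1/4}} .
\]
The second term again contributes at most $CR^*(\xi)$. By \eqref{fubini}, the first one
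contributes at most $CM_\sigma w(\xi)$, where
\[
w(\zeta)=\int_{\Gamma(\zeta)}|Q1|\,|R|\,\frac{dy}{\rho^{n+1}} .
\]
Therefore $\NN G\lesssim M_\sigma h+R^*+M_\sigma w$. Finally, for $g\ge0$, Fubini,
\eqref{carleson} and \eqref{Qbound} give
\[
\int wg\,d\sigma\lesssim\int_\Omega|R|\,|Q1|\,\PP g\,\frac{dy}\rho
\le C_\sigma\|R\|_Y\|g\|_{L^2(\sigma)} .
\]
So $\|w\|_{L^2(\sigma)}\le C_\sigma\|R\|_Y$, and the lemma follows.
\end{proof}

\subsection{The function $U$}
If $F$ were a hyperplane, the function in the next lemma would be $\frac12\dist(x,F)^2$.

\begin{lemm}\label{lemU}
There is $U\in C^\infty(\Omega)$ such that $|\nabla U|\lesssim\rho$,
$|\nabla^2U|\lesssim1$, and the function $a=|\Delta U-1|+\rho|\nabla^3U|$ satisfies
$\|a\|_\CC\le C_\sigma$.
\end{lemm}

\begin{proof}
Let $\beta_i=\beta(\xi_i,10\rho_i)\lesssim1$, and let $L_i$ be a minimizing hyperplane. It
lies within distance $C\rho_i$ of $\xi_i$. Put $q_i=\frac12\dist(\cdot,L_i)^2$. This is a
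quadratic polynomial with $\Delta q_i=1$. We first show that, if $2W_i\cap2W_j\ne\varnothing$,
then
\begin{equation}\label{planes}
|q_i-q_j|\lesssim(\beta_i+\beta_j)\rho_i^2\quad\text{in }B(\xi_i,2\rho_i)\supset2W_i .
\end{equation}

Put $b=\beta_i+\beta_j$ and $B=B(\xi_i,\rho_i)$. We have $\rho_i\approx\rho_j$ and
$B\subset B(\xi_j,10\rho_j)$. By Chebyshev's inequality, the points of $F\cap B$ within
distance $Cb\rho_i$ of both $L_i$ and $L_j$ carry at least half of $\sigma(B)$. By
AD-regularity, the $c\rho_i$-neighborhood of any $(n-1)$-plane carries at most a quarter of
$\sigma(B)$, if $c$ is small. So we can choose $y_0,\dots,y_n$ among those points, each at
distance at least $c\rho_i$ from the affine span of the previous ones.

Let $\ell$ be a signed distance to their span, and let $\ell_j$ be a signed distance to
$L_j$. Write $\ell_j=\kappa\ell+e$, where $e$ is affine and $\nabla e\perp\nabla\ell$. The
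values at $y_0,\dots,y_n$ show that $|e|+\rho_i|\nabla e|\lesssim b\rho_i$ in $2B$. Also
$\kappa^2=1-|\nabla e|^2$. Hence $|\ell_j^2-\ell^2|\lesssim b\rho_i^2$ in $2B$. The same
holds for $L_i$, and \eqref{planes} follows.

Let $\{\varphi_j\}$ be a smooth partition of unity on $\Omega$ with
$\supp\varphi_j\subset2W_j$ and $|\nabla^k\varphi_j|\lesssim\rho_j^{-k}$. Define
$U=\sum_j\varphi_jq_j$. In $W_i\cap\Omega$ we have $U-q_i=\sum_j\varphi_j(q_j-q_i)$. Since
$q_j-q_i$ is a quadratic polynomial, \eqref{planes} controls its derivatives too. Therefore
\[
|\nabla^k(U-q_i)|\lesssim\rho^{2-k}\sum_j\beta_j\chi_{2W_j}\quad
\text{in }W_i\cap\Omega,\qquad k\le3 .
\]
This gives the pointwise bounds, and also $a\lesssim\sum_j\beta_j\chi_{2W_j}$. The Carleson
bound follows from \eqref{packing}, with $\gamma=\beta$, and \eqref{geom}.
\end{proof}

\subsection{The estimate on $Z$}

\begin{lemm}\label{lemZ}
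If $G$ is a Lipschitz vector field with compact support in $\Omega$, then
$\|\Pi G\|_X\le C_\sigma\|G\|_Z$.
\end{lemm}

\begin{proof}
Let $V=\nabla U$, and define the vector field $D$ by
\[
D_i=\sum_j\partial_j(G_iV_j-G_jV_i).
\]
By antisymmetry $\Div D=0$, so $\Pi D=0$. Since $|V|\lesssim\rho$ and $\nabla^2U$ is
symmetric,
\begin{align*}
\nabla(V\cdot G)&=(\nabla^2U)G+O(\rho|\nabla G|),\\
D&=(\Delta U)G-(\nabla^2U)G+O(\rho|\nabla G|).
\end{align*}
Adding these identities, we find that
\[
G=\nabla(V\cdot G)+D+R,\qquad|R|\lesssim a|G|+\rho|\nabla G| .
\]
All three terms are bounded and compactly supported. Consequently
\[
\Pi G=\nabla(V\cdot G)+\Pi R=(\nabla^2U)G+O(\rho|\nabla G|)+\Pi R .
\]
By \eqref{carleson} and Lemma \ref{lemU}, $\|R\|_Y\le C_\sigma\|G\|_Z$, so Lemma \ref{lemY}
controls the last term. The middle term has norm at most $C\|G\|_Z$ in $Y$. The first term
has norm at most $C_\sigma\|G\|_Z$ in $Z$, because $|\nabla^2U|\lesssim1$ and
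$\rho|\nabla((\nabla^2U)G)|\lesssim a|G|+\rho|\nabla G|$.
\end{proof}

\section{Proof of Proposition \ref{main}}\label{sec6}

Let $H=A-I$. Fix $\chi\in C_c^\infty(B(0,5))$, with $0\le\chi\le1$ and $\chi=1$ in $B(0,4)$.

\begin{lemm}\label{lemH}
If \eqref{small} holds, then $\|\Pi(\chi HG)\|_X\le C_\sigma\eta\|G\|_X$ for every vector
field $G\in X$.
\end{lemm}

\begin{proof}
Let $\gamma_i$ be the $L^2$ mean oscillation of $A$ on $5W_i$. Then
$\gamma_i\lesssim\omega_A(t)$ for $11\rho_i<t<22\rho_i$. Subtracting from $H$ its mean on
$5W_i$, we see that
\[
\sup_{W_i}\rho|\nabla H^\flat|+\Bigl(\fint_{W_i}|H-H^\flat|^2\Bigr)^{1/2}\lesssim\gamma_i .
\]
So the argument for \eqref{packing}, with $\gamma(\zeta,t)=\omega_A(t)$, gives
\[
\|\rho\nabla H^\flat\|_\CC+\|H-H^\flat\|_\CC\lesssim\eta .
\]
Also $|H|,|H^\flat|\le\eta$ in $\Omega$. Given $G=G_1+G_2$, write
\[
\chi HG=\chi\bigl(HG_1+(H-H^\flat)G_2\bigr)+\chi H^\flat G_2 .
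\]
By \eqref{easycar} and \eqref{carleson}, the norm in $Y$ of the first summand and the norm
in $Z$ of the second one are at most $C\eta(\|G_1\|_Y+\|G_2\|_Z)$. Apply Lemmas \ref{lemY}
and \ref{lemZ}.
\end{proof}

\begin{proof}[\bf End of the proof of Proposition \ref{main}]
We may assume $\eta\le1$. Put $W=\Pi(\chi H\nabla u)$ and $h=\nabla u+W-G_f$. The field $h$
is curl free in $\Omega$. In $B(0,4)$ we have
\[
\Div h=\Div(A\nabla u)+f\mu=0,
\]
so $h$ is harmonic there. By Lemma \ref{energy} for the Laplacian,
$\|h\|_{L^2(\Omega)}\lesssim\mathcal I$.

Let $\chi_1\in C_c^\infty(B(0,3))$ equal $1$ in $B(0,2)$. Interior estimates give
$\|\chi_1h\|_Z\lesssim\mathcal I$. Since $\rho\ge1$ outside $B(0,2)$, we also have
$\|(1-\chi_1)h\|_Y\lesssim\mathcal I$. Thus $\|h\|_X\lesssim\mathcal I$, with a constant
depending only on $n$ and $C_0$.

By Lemmas \ref{lemH} and \ref{lemGf},
\[
\|W\|_X\le C_\sigma\eta\|\nabla u\|_X\le C_\sigma\eta\bigl(\|W\|_X+\mathcal I\bigr).
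\]
The norm $\|W\|_X$ is finite because $W\in L^2$. So $\|W\|_X\le\mathcal I$ if $\eta$ is small
enough in terms of $C_\sigma$. Then
\[
\|\nabla u-G_f\|_X=\|h-W\|_X\lesssim\mathcal I,\qquad\|\nabla u\|_X\le C_\sigma\mathcal I .
\]
Lemma \ref{lemmax} gives \eqref{comp1} and \eqref{comp2}.
\end{proof}

\section{Proof of Theorem \ref{teo2}}

Under the Dini condition, the averages of $A$ over shrinking balls converge uniformly. So
we may assume that $A$ is continuous. Also
$\omega_A^2\le2\|A\|_\infty\,\omega_{A,1}$, and thus Theorem \ref{teo1} applies. It remains
to show that $T_\mu$ is bounded if and only if $\oT_\mu$ is bounded.

We use the theorem of Dong and Kim \cite[Theorem 1.5 and its proof]{DK}. A weak solution of
$L_Av=0$ in $B(0,4)$ belongs to $C^1(\overline B(0,1))$. The supremum and a modulus of
continuity of $\nabla v$ there are controlled by $\|\nabla v\|_{L^1(B(0,4))}$. These bounds
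are uniform for the rescaled matrices $A(x_0+r\,\cdot)$, $0<r\le1$. Together with
\eqref{annulus}, they give $|K(x,y)|\lesssim|x-y|^{-n}$ on bounded sets.

We now pass to harmonic coordinates. Fix $x_0\in\supp\mu$. For $1\le j\le n+1$, solve the
equation with matrix $A(x_0+r\,\cdot)$ in $B(0,4)$ and boundary data $x_j$. As $r\to0$, these
solutions tend to $x_j$ in $W^{1,2}$, and hence in $C^1(\overline B(0,1))$. So, near $x_0$,
there is a $C^1$ diffeomorphism $\Phi$ whose components are solutions.

A function $v$ solves $L_Av=0$ near $x_0$ if and only if $\tilde v=v\circ\Phi^{-1}$ solves
$L_{\tilde A}\tilde v=0$, where
\[
\tilde A=\bigl(|\det D\Phi|^{-1}D\Phi\,A\,D\Phi^T\bigr)\circ\Phi^{-1}.
\]
This matrix is continuous and elliptic. Its columns are divergence free, because the
coordinate functions are solutions. Hence
$L_{\tilde A}w=-\sum\tilde a_{ij}\partial_{ij}w$ for $w\in W^{2,2}_{loc}$.

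In any small ball, solve this nondivergence equation with boundary values $\tilde v$
\cite[Corollary 9.18]{GT}. The solution is also a weak solution, so it equals $\tilde v$ by
the maximum principle. The interior $W^{2,p}$ estimates \cite[Theorem 9.11]{GT}, with
$p=2(n+1)$, then give scale invariant $C^{1,1/2}$ bounds for $\tilde v$.

Apply this to $v=\E_A(\cdot,y)$. For $x$ near $x_0$, $y\in\supp\mu$, $\ve$ small,
$|x-y|>4\ve$ and $z\in B(x,\ve)$, we obtain
\[
\bigl|D\Phi(z)^{-T}K(z,y)-D\Phi(x)^{-T}K(x,y)\bigr|\lesssim\frac{\ve^{1/2}}{|x-y|^{n+1/2}} .
\]
Multiply by $D\Phi(z)^T$, average in $z$, and integrate against $f\mu$. The points with
$|x-y|\le4\ve$ are handled by the size of $K$. The result is
\[
\oT_{\mu,\ve}f(x)=\mathsf M_\ve(x)\,T_{\mu,\ve}f(x)+O(M_\mu f(x)),\qquad
\mathsf M_\ve(x)=\Bigl(\fint_{B(x,\ve)}D\Phi^T\Bigr)D\Phi(x)^{-T}.
\]
As $\ve\to0$, $\mathsf M_\ve\to I$ uniformly near $x_0$. Finitely many such neighborhoods
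cover $\supp\mu$, and both families of operators are uniformly bounded when $\ve$ is bounded
below. The theorem follows.\qed

\section{Proof of Theorem \ref{teo3}}

Write $x=(x',x'')\in\R^2\times\R^{n-1}$, and identify $\R^2$ with $\mathbb C$. For a
quasiconformal map $\Phi$ of the plane with Jacobian $J_\Phi$, put
\[
A'=J_\Phi\,(D\Phi^TD\Phi)^{-1},\qquad A(x)=\begin{pmatrix}A'(x')&0\\0&I\end{pmatrix}.
\]
All our examples are of this form. We use standard facts on quasiconformal maps from
\cite{AIM}. By a change of variable,
\begin{equation}\label{conf}
\int A'\nabla(W\circ\Phi)\cdot\nabla(\varphi\circ\Phi)=\int\nabla W\cdot\nabla\varphi .
\end{equation}
In particular, $L_{A'}$ has fundamental solution $-\frac1{2\pi}\log|\Phi(x')-\Phi(y')|$. We
denote its single layer potential by $S'$. Below, $\tau>0$ is a small constant.

\subsection{The Riesz products}
Assume that $\int_0^1\omega(r)^2\,dr/r=\infty$. For $j\ge0$ put
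\[
\omega_j=\tau\min\bigl(\omega(4^{-j})/\omega(1),\,(j+1)^{-1/2}\bigr).
\]
Then $\omega_0=\tau$, and $\omega_j/4\le\omega_{j+1}\le\omega_j$ by concavity. Cauchy's
condensation test shows that $\sum\omega_j^2=\infty$. For $j\ge1$ set
\[
a_j=\omega_j-\tfrac14\omega_{j-1}=\tfrac34\omega_j-\tfrac14(\omega_{j-1}-\omega_j).
\]
These numbers satisfy
\begin{equation}\label{aj}
0\le a_j\le\tau j^{-1/2},\qquad\sum_{j\le k}4^ja_j\le4^k\omega_k,\qquad
\sum_j|a_{j+1}-a_j|\le2\tau,\qquad\sum_ja_j^2=\infty .
\end{equation}

Let $c_j=a_j$ for all $j$ (the \emph{real case}), or $c_j=ia_j$ for all $j$ (the
\emph{imaginary case}). Fix an even smooth function $\vartheta$, nonincreasing on
$[0,\infty)$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1,\infty)$. For $t\ne0$, define
\[
p(s,t)=\prod_{j\ge1}\bigl(1+c_j\vartheta(4^jt)\cos4^js\bigr),\qquad
\Psi(s+it)=\int_0^sp(s',t)\,ds'+it\,p(s,t).
\]
Let also $p_k(s)=\prod_{j\le k}(1+c_j\cos4^js)=p(s,4^{-k-1})$.

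\begin{lemm}\label{lemPsi}
If $\tau$ is small, then $\Psi$ extends to a quasiconformal map of $\mathbb C$. In the real
case, $\Phi=\Psi$ gives a matrix $A\in C^\omega$. In the imaginary case, so does
$\Phi=\Psi^{-1}$. Moreover,
\begin{equation}\label{qs}
|\Psi(z)-\Psi(s)|\approx|z-s|\,|p(s,|z-s|)|\qquad(s\in\R,\ z\in\mathbb C).
\end{equation}
\end{lemm}

\begin{proof}
For $|t|\ge1/4$, $\Psi$ is the identity. Let $4^{-k-1}\le|t|\le4^{-k}$, with $k\ge1$. Then
\[
p(s,t)=p_{k-1}(s)\bigl(1+c_k\vartheta(4^kt)\cos4^ks\bigr).
\]
By \eqref{aj}, the derivatives of $p$ of order $m=1,2$ are $O(4^{mk}\omega_k|p|)$. Also
\begin{equation}\label{slow}
\Bigl|\log\frac{|p_k(s')|}{|p_k(s)|}\Bigr|\lesssim\sum_{j\le k}a_j\min(1,4^j|s-s'|)
\lesssim\tau\log(2+4^k|s-s'|).
\end{equation}

The even trigonometric polynomial $g(s)=p_{k-1}(s)\cos4^ks$ has its frequencies in
$\frac234^k\le|\lambda|\le\frac434^k$. So its primitive vanishing at $0$ equals
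$\int\kappa(4^k(s-s'))g(s')\,ds'$ for a fixed Schwartz function $\kappa$. By \eqref{slow},
this primitive is $O(4^{-k}|p(s,t)|)$. Hence
$|\int_0^s\partial_t^mp\,ds'|\lesssim4^{(m-1)k}\omega_k|p|$ for $m=1,2$. Regarding $p$ as
the linear map of multiplication by $p$, we conclude that
\begin{equation}\label{DPsi}
|D\Psi-p|+|t|\,|D^2\Psi|\lesssim\omega_k|p| .
\end{equation}

For small $\tau$ we have $|p|\lesssim|t|^{-1/4}$ when $|t|\le1$. So $\Psi$ extends
continuously to each closed half-plane. The two extensions agree on $\R$, because $p$ is
even in $t$. Thus $\Psi\in W^{1,2}_{loc}$, $\Psi$ is quasiregular by \eqref{DPsi}, and
$\Psi(z)-z$ is bounded. Therefore $\Psi$ is proper, and every point with large imaginary
part has exactly one preimage. By Stoilow factorization, $\Psi$ is quasiconformal.

Let $t=|z-s|$. By quasisymmetry, $|\Psi(z)-\Psi(s)|^2$ is comparable to the area of
$\Psi(B(s+it,t/2))$. This area is comparable to $t^2|p(s,t)|^2$, which proves \eqref{qs}.

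Let $M$ be either $J_\Psi(D\Psi^TD\Psi)^{-1}$ or $D\Psi D\Psi^T/J_\Psi$, with $M=I$ on $\R$.
By \eqref{DPsi},
\[
|M-I|+|t||\nabla M|\lesssim\tau\omega(|t|)/\omega(1).
\]
Let $h=|z-z'|$, where $z=s+it$. Use the bound for $M-I$ if $h\ge|t|/2$, and the bound for
$\nabla M$ otherwise. By concavity, $|M(z)-M(z')|\lesssim\tau\omega(h)/\omega(1)$. In the real
case $A'$ is the first of these matrices. In the imaginary case $A'=M\circ\Phi$, where $M$ is
the second one, and $\Phi$ is Lipschitz because $|p|\ge1$. So $A\in C^\omega$ if $\tau$ is
small.
\end{proof}

\subsection{Proof of part (a)}
Take the real case and write $x'=s+it$. The operator $L_A$ is invariant under
$t\mapsto-t$. The function $v=\operatorname{Im}\Psi=tp(s,t)$ is a solution, which is odd in
$t$ and positive for $t>0$.

Let $\mu$ be $\HH^n$ restricted to the three rectangles
$[0,2\pi]\times\{t\}\times[0,1]^{n-1}$, $t\in\{-1,0,1\}$. This measure is uniformly
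rectifiable. Let $f=t$. Up to an additive constant, $u=S(f\mu)$ is the odd extension of the
Green potential of the top rectangle in $\{t>0\}$. By the boundary Harnack principle
\cite{CFMS}, $u\ge cv$ in the part of $\{t>0\}$ near the middle rectangle.

Let $x=(s,0,x'')$ belong to the middle rectangle, and let $\ve=4^{-k-1}$ be small. By the
divergence theorem and \eqref{slow},
\[
\fint_{B(x,\ve)}\partial_tu\approx\frac1{\ve^{n+2}}\int_{\partial B(x,\ve)}u\,t\,d\HH^n
\gtrsim\frac1{\ve^{n+2}}\int_{\partial B(x,\ve)}t^2p\,d\HH^n\gtrsim p_k(s).
\]
By Parseval's identity, $\int_0^{2\pi}p_k^2\,ds=2\pi\prod_{j\le k}(1+a_j^2/2)$, which tends
to infinity. So $\|\oT_{\mu,\ve}f\|_{L^2(\mu)}$ is unbounded.\qed

\subsection{Proof of part (b)}
Take the imaginary case. Put $\theta(s,t)=|p(s,t)|$ and $\theta_k=|p_k|$. The function
$\theta\ge1$ is nonincreasing in $t>0$. For small $\tau$, the function $t^{1/2}\theta(s,t)$
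is increasing, and $\theta_k(s)\le2\theta_k(s')$ when $|s-s'|\le4^{-k}$.

\medskip\noindent{\bf The measure.}
The function $\cos^2y+\cos^24y$ has a positive minimum. Using the third property in
\eqref{aj}, we deduce that, for $k<l$ and all $s$,
\[
c\sum_{k<j\le l}a_j^2-C\tau^2\le\log\frac{\theta_l(s)}{\theta_k(s)}\le\sum_{k<j\le l}a_j^2 .
\]
So there are an absolute constant $C_1$ and integers $0=k_0<k_1<\cdots$ such that
\begin{equation}\label{blocks}
100\le\theta_{k_{m+1}}/\theta_{k_m}\le C_1\quad\text{on }\R .
\end{equation}
The differences $k_{m+1}-k_m$ are as large as we wish if $\tau$ is small. Put
$t_m=4^{-k_m}$.

We define densities $w_m$, starting with $w_0=\chi_{[0,1)}$. Suppose that $w_m$ is constant
on each $4$-adic interval $I$ of length $t_{m+1}$, and that
$\theta_{k_m}/8\le w_m\le2\theta_{k_m}$ wherever $w_m\ne0$. If $w_m\ne0$ on $I$, let $s_I$ be
the left endpoint of $I$. Choose a power $\lambda_I$ of $4$ with
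\[
\theta_{k_{m+1}}(s_I)/4<\lambda_Iw_m(s_I)\le\theta_{k_{m+1}}(s_I).
\]
By \eqref{blocks}, $4\le\lambda_I\le8C_1$. Let $w_{m+1}=\lambda_Iw_m$ on the leftmost
subinterval of $I$ of length $|I|/\lambda_I$, and let $w_{m+1}=0$ elsewhere. This preserves
the mass of each $I$ and the induction hypothesis.

The measures $w_m\,ds$ converge weakly to a measure $\nu$ on $[0,1]$. Every $4$-adic interval
$I$ of length $4^{-k}\le1$ has either measure $0$ or measure $\nu(I)\approx|I|\theta_k(s_I)$.
Hence
\begin{equation}\label{nu}
\nu(B(s,t))\lesssim t\,\theta(s,t),\quad
\text{with comparability if }s\in\supp\nu\text{ and }t\le1 .
\end{equation}
By \eqref{qs}, the image $\mu'$ of $\nu$ under $\Psi$ is $1$-AD-regular. Let
$E'=\supp\mu'$ and
\[
\mu=\mu'\times\LL^{n-1}|_{[0,1]^{n-1}} .
\]

Let $s\in\supp\nu$. For each $m\ge1$, $\supp\nu$ has a gap of length comparable to $t_m$
within distance $t_m$ of $s$. Along a subsequence, the maps
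$z\mapsto(\Psi(s+t_mz)-\Psi(s))/(t_m\theta(s,t_m))$ converge to a quasiconformal map, and the
sets $(\supp\nu-s)/t_m$ converge to a proper closed subset of $\R$. So some blow-up of $E'$ at
$\Psi(s)$ is homeomorphic to a proper closed subset of $\R$, and it is not a line. At almost
every point of a rectifiable piece of an AD-regular set, all blow-ups are hyperplanes. Thus
$\mu$ is purely unrectifiable.

\medskip\noindent{\bf The estimate in the plane.}
For $\xi\in E'$, write $[w]_\ve(\xi)=(\fint_{B(\xi,\ve)}|\nabla w|^2)^{1/2}$. We claim that
\begin{equation}\label{planar}
\bigl\|[S'(f\mu')]_\ve\bigr\|_{L^2(\mu')}\lesssim\|f\|_{L^2(\mu')}\qquad(\ve>0).
\end{equation}
This proves (b) for $n=1$. By Lemma \ref{energy} we may assume $\ve\le1$. We identify $f$
with $f\circ\Psi\in L^2(\nu)$.

For $\xi=\Psi(s)$, define $h=h(s,\ve)$ by $h\,\theta(s,h)=\ve$. By \eqref{qs},
\begin{equation}\label{balls}
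B(s,ch)\subset\Phi(B(\xi,\ve))\subset B(s,C_2h).
\end{equation}
By Lemma \ref{energy}, the part of $f$ supported in $B(s,2C_2h)$ contributes to
$[S'(f\mu')]_\ve(\xi)$ at most $C(\ve^{-1}\int_{B(\xi,C\ve)}|f|^2d\mu')^{1/2}$. This has norm
at most $C\|f\|_{L^2(\mu')}$ in $L^2(\mu')$.

The potential of the rest of $f$ is $W\circ\Phi$, where $W$ is a logarithmic potential. By
\eqref{conf}, it contributes at most $C(h/\ve)\sup_{B(s,C_2h)}|\nabla W|$. By \eqref{nu} and
the monotonicity of $\theta$, this is at most
\begin{equation}\label{far}
\frac C{\theta(s,h)}\Bigl|\int_{|s-s'|>h}\frac{f(s')\,d\nu(s')}{s-s'}\Bigr|+CM_\nu f(s).
\end{equation}

We split the integral into blocks of scales. Let
\[
H_lf(s)=\frac1{\theta_{k_l}(s)}\sup_{t_{l+1}\le t\le t_l}
\Bigl|\int_{t<|s-s'|\le t_l}\frac{f(s')\,d\nu(s')}{s-s'}\Bigr| .
\]
These operators are uniformly bounded in $L^2(\nu)$. To see this, fix a $4$-adic interval
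$I$ of length $t_l$. On $I$, $H_lf$ depends only on $f|_{3I}$. The measure
$\tilde\nu=\nu|_{3I}/\theta_{k_l}(s_I)$ gives mass at most $Ct_{l+1}$ to intervals of length
$t_{l+1}$. Let $g$ and $\tilde g$ be the step functions with the same integrals as
$f\tilde\nu$ and $|f|\tilde\nu$ on the $4$-adic intervals of that length. Their norms in
$L^2(\R)$ are at most $C\|f\|_{L^2(\tilde\nu)}$. For $s\in I$, $H_lf(s)$ is controlled by the
maximal Hilbert transform of $g$ plus the maximal function of $\tilde g$, evaluated at any
point of the small interval containing $s$. So $H_l$ is bounded from $L^2(\tilde\nu)$ to
$L^2(\tilde\nu|_I)$. Multiply by $\theta_{k_l}(s_I)$ and sum over $I$.

We have $c\ve^2\le h(s,\ve)\le\ve$ for all $s$. Let $m$ be the least integer with
$t_m\le c\ve^2$; it does not depend on $s$. Since $a_j^2\le\tau^2/j$, the sum of $a_j^2$ over
$c\ve^2\le4^{-j}\le\ve$ is bounded. Together with \eqref{blocks}, this gives
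$\theta(s,h)\approx\theta_{k_m}(s)$. So the first term in \eqref{far} is at most
$C\sum_{l<m}100^{\,l-m}H_lf(s)$, and \eqref{planar} follows.

We also need the following fact. If $L_{A'}w=0$ in $B(\xi,r)$, with $\xi\in E'$, then
\begin{equation}\label{lip}
[w]_\ve(\xi)\lesssim[w]_r(\xi)\qquad(\ve\le r).
\end{equation}
This follows from \eqref{conf}, \eqref{balls}, the subharmonicity of
$|\nabla(w\circ\Psi)|^2$, and the inequality $h(s,\ve)/h(s,r)\le\ve/r$.

\medskip\noindent{\bf Higher dimensions.}
Let $n\ge2$ and $u=S(f\mu)$. By Lemma \ref{energy}, $\nabla u\in L^2(\R^{n+1})$. Extend $f$
by zero and take Fourier transforms in $x''$. For almost every frequency, of modulus
$\lambda>0$, we have $\hat u\in W^{1,2}(\R^2)$ and
\[
L_{A'}\hat u+\lambda^2\hat u=\hat f\mu' .
\]
By Jensen's inequality and Plancherel's theorem, it suffices to prove that
\begin{equation}\label{fourier}
\int\fint_{B(\xi,\ve)}\bigl(|\nabla\hat u|^2+\lambda^2|\hat u|^2\bigr)\,dx'\,d\mu'(\xi)
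\lesssim\|\hat f\|^2_{L^2(\mu')},
\end{equation}
uniformly in $\ve$ and $\lambda$.

Let $\mathbb E=\int(|\nabla\hat u|^2+\lambda^2|\hat u|^2)$. For any planar measure $\nu'$
with $1$-growth, the trace inequality on squares of side $1/\lambda$ gives
$\int|\hat u|^2d\nu'\lesssim\mathbb E/\lambda$. Using this for $\mu'$ and testing the equation
with $\hat u$, we get
\[
\lambda\mathbb E\lesssim\|\hat f\|^2_{L^2(\mu')}.
\]
Using it for the convolution of $\mu'$ with $\chi_{B(0,\ve)}/(\pi\ve^2)$, we bound the second
term in \eqref{fourier}. The first term is at most $C\mathbb E/\ve$, which is enough if
$\lambda\ve\ge1$.

Suppose then that $r=1/\lambda>\ve$. Cover $E'$ by discs $B$ of radius $r$, centered on $E'$,
whose doubles have bounded overlap. For each $B$, put $g=-\lambda^2\hat u\chi_{2B}$ and write
\[
\hat u=u_1+u_2+u_3,\qquad u_1=S'(\hat f\chi_{2B}\mu'),\qquad u_2=S'(g\LL^2).
\]
Then $L_{A'}u_3=0$ in $2B$. The function $u_1$ is controlled by \eqref{planar}.

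If $\tilde g$ is supported in a disc $D$ of radius $\ell$, then Lemma \ref{energy}, applied
to the measure $\ell^{-1}\LL^2|_D$, gives
$\|\nabla S'(\tilde g\LL^2)\|_{L^2(2D)}\lesssim\ell\|\tilde g\|_{L^2}$. Split $g$ into its part
in $B(\xi,\ve)$ and its parts in dyadic annuli around $\xi\in E'\cap B$. With \eqref{lip}, we
obtain
\[
[u_2]_\ve(\xi)\lesssim\sum_{j\ge0:\,2^j\ve\le6r}\|g\|_{L^2(B(\xi,2^j\ve))} .
\]
By Fubini, the $j$-th term has norm at most $C(2^j\ve)^{1/2}\|g\|_{L^2}$ in $L^2(\mu')$. So
$\int_B[u_2]_\ve^2\,d\mu'\lesssim r\|g\|^2_{L^2}$. Finally, by \eqref{lip} and Lemma
\ref{energy},
\[
\int_B[u_3]_\ve^2\,d\mu'\lesssim\frac1r\int_{2B}|\nabla u_3|^2
\lesssim\frac1r\int_{2B}|\nabla\hat u|^2+\int_{2B}|\hat f|^2d\mu'+r\|g\|^2_{L^2}.
\]
Summing over $B$ gives the bound $C(\|\hat f\|^2_{L^2(\mu')}+\lambda\mathbb E)$. This proves
\eqref{fourier} and part (b).\qed

\subsection{Proof of part (c)}
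Now put $a_j=\tau\omega(4^{-j})/\omega(1)$, so that $\sum a_j=\infty$. Start with the closed
unit disc. Replace each disc of center $z_0$ and radius $r$ by the four discs of radius $r/4$
centered at $z_0+\frac r2i^l$, $0\le l\le3$, and iterate. If these four discs are dilated by
$4/3$, they are still disjoint and contained in the interior of their parent. The limit set
$E'$ is a four corner Cantor set. Let $\mu'$ be its natural measure, and let
$\mu=\mu'\times\LL^{n-1}|_{[0,1]^{n-1}}$. Then $\mu$ is $n$-AD-regular and purely
unrectifiable.

Fix a smooth nonincreasing function $\vartheta$, equal to $1$ on $[0,1]$ and to $0$ on
$[4/3,\infty)$. For each disc $D$ of generation $j$, with center $z_D$, let
\[
g_j(z)=z_D+(z-z_D)\exp\bigl(-a_j\vartheta(4^j|z-z_D|)\bigr)\quad\text{for }z\in\tfrac43D,
\]
and let $g_j(z)=z$ elsewhere. By induction, $g_1\circ\dots\circ g_k$ is a similarity of ratio
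$\exp(-\sum_{j\le k}a_j)$ on each disc of generation $k$. These maps are uniformly
quasiconformal, and they converge uniformly to a quasiconformal map $\Phi$. Since the ratios
tend to $0$, $\Phi$ is differentiable at each point of $E'$, with $D\Phi=0$.

On each annulus $\frac43D\setminus D$ of generation $j$, $\Phi$ is $g_j$ followed by a
similarity. Outside these disjoint annuli, $A'=I$. On an annulus of generation $j$ we have
$|A'-I|+4^{-j}|\nabla A'|\lesssim a_j$, and $A'=I$ on its boundary. By concavity,
$A\in C^\omega$ if $\tau$ is small. If $n=1$, then $K(x,y)=0$ for all distinct $x,y\in E'$,
and we are done.

Let $n\ge2$ and $w=\E_A(\cdot,y)$. As $A$ does not depend on $x''$, all derivatives of $w$ in
$x''$ are solutions away from $y$. So they are continuous. For fixed $x''$, the function
$W=w(\Phi^{-1}(\cdot),x'')$ satisfies
\[
-\Delta W=J_{\Phi^{-1}}\,(\Delta_{x''}w)(\Phi^{-1}(\cdot),x'')
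\]
away from the pole. The discs of generation $j$ have total area $\pi4^{-j}$, and
$J_\Phi\gtrsim e^{-2\tau j}$ outside them. Thus $J_\Phi^{-2}$ is locally integrable, which
means that $J_{\Phi^{-1}}\in L^3_{loc}$. Hence $W$ is $C^1$. It follows that $w$ is
differentiable at every $x\ne y$ with $x'\in E'$, and that
\[
K(x,y)=(0,k(x,y)),\qquad k(x,y)=\nabla_{x''}\E_A(x,y).
\]

The function $\E_A$ is symmetric and depends only on $x'$, $y'$ and $|x''-y''|$. So $k$ is
antisymmetric, and it is a solution in each variable off the diagonal. By \eqref{annulus} and
the De Giorgi--Nash--Moser estimates, $k$ is a standard Calder\'on--Zygmund kernel of
dimension $n$. It is odd in $x''-y''$, so all its truncations annihilate the function $1$
with respect to $\mu'\times\LL^{n-1}$. By the $T1$ theorem, these truncations are uniformly
bounded in $L^2(\mu'\times\LL^{n-1})$, and therefore in $L^2(\mu)$.\qed

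\end{document}
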